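\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bbeta}{\boldsymbol\beta}
\newcommand{\bPhi}{\boldsymbol\Phi}
\newcommand{\bM}{\boldsymbol M}
\newcommand{\bI}{\boldsymbol I}
\newcommand{\bX}{\boldsymbol X}
\newcommand{\bGamma}{\boldsymbol\Gamma}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Sliced Orthogonal Complement Regression\\ and the Complexity of List Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
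\maketitle

\begin{abstract}
Linear regression with a majority of outliers is a basic problem in algorithmic robust statistics. When only a fraction $\alpha$ of the data follows a linear model with Gaussian predictors in $\R^p$, the goal is a short list containing a good estimate. The standard efficient algorithms use $p^{O(\alpha^{-4})}$ observations, whereas the known statistical query lower bound is $p^{\Omega(\alpha^{-1/2})}$. We show that the correct exponent is exactly $\lfloor 1/\alpha\rfloor$, for every fixed $\alpha\in(0,1)$. The proposed sliced orthogonal complement (SOC) regression reduces the problem to a family of projected mean-shift outlier models, each handled by a concave M-estimation problem. From $O(p^{\lfloor1/\alpha\rfloor})$ observations it returns, in polynomial time, at most $\lfloor1/\alpha\rfloor$ vectors, one of which is accurate to the order of the noise level. In particular, any outlier fraction below one half can be handled efficiently with $O(p)$ observations. Lower bounds for statistical query algorithms and low-degree tests match the sample size up to logarithmic factors.
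\end{abstract}

\section{Introduction}
\label{sec:intro}

Data pooled from many unverified sources may contain more bad records than good ones. No single estimate can then be trusted, since the bad records can imitate several plausible models at once. \emph{List-decodable learning} \citep{csv17} therefore asks for a few candidates, at least one of which is accurate. In the regression version, a fraction $\alpha$ of the pairs $(\bx_i,y_i)\in\R^p\times\R$ obeys $y_i=\bx_i^T\bbeta+e_i$ with standard Gaussian predictors. An adversary supplies the remaining pairs.

If computation is free, a sample size linear in $p$ is enough \citep{dkpps21}. The efficient algorithms of \citet{kkk19} and \citet{ry20} use $p^{O(\alpha^{-4})}$ observations. \citet{dkpps21} showed that statistical query (SQ) algorithms need $p^{\Omega(\alpha^{-1/2})}$. So the price of efficiency is a power of $p$ that grows as $\alpha$ decreases, but to our knowledge even the order of this power has remained open.

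Our approach has a parallel in the robust orthogonal complement PCA (ROC-PCA) of \citet{slw16}. They observed that inliers and outliers can look alike in the original coordinates and still separate clearly in an unknown orthogonal complement. There the inliers sit at a common location, and the outliers are shifted away from it. In regression the obvious complement is the normal vector $(\bbeta,-1)$ of the true hyperplane, and the inliers sit at zero. We use a different one. If the data are sliced by their residuals from a trial fit, then each slice follows the model of \citet{slw16}. The complement is now the direction of the fitting error, and the location \emph{varies from slice to slice}. Locations far from zero are expensive for the adversary to disguise, and the total expense can be calculated exactly.

This paper develops residual slicing into \emph{sliced orthogonal complement} (\textbf{SOC}) \emph{regression}. For fixed $\alpha$, the method runs in polynomial time, needs $O(p^{\lfloor1/\alpha\rfloor})$ observations, and returns a list of the smallest possible size $\lfloor1/\alpha\rfloor$. We also prove that SQ algorithms and low-degree tests cannot lower the exponent. The computational sample complexity is thus a staircase: $p$ for $\alpha>1/2$, $p^2$ for $1/3<\alpha\le1/2$, $p^3$ for $1/4<\alpha\le1/3$, and so on.

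Section~\ref{sec:survey} surveys earlier work. Section~\ref{sec:form} derives the sliced model and the associated M-estimator, and Section~\ref{sec:comp} describes the algorithm. The upper and lower bounds are stated in Section~\ref{sec:theory}. Section~\ref{sec:concl} concludes, and Section~\ref{sec:proofs} contains all proofs.

\section{Survey of Robust Regression}
\label{sec:survey}

We group the relevant literature into four classes and mention only the work closest to ours.

\paragraph{Trimming and mean-shift based methods}
Least trimmed squares \citep{r84} tolerates nearly one half of outliers, but no polynomial-time algorithm for it is known in high dimensions. \citet{so11} gave each observation a sparse shift parameter and related the penalized problem to M-estimation. \citet{slw16} moved the shifts into an orthogonal complement. Their oracle inequality concerns the global minimizer of a nonconvex problem. Among convex methods, $\ell_1$ regression corrects a fraction of about $0.239$ of the responses \citep{dmt07}. That result lets the adversary choose which responses to alter but not touch the predictors, so its model is not comparable with ours.

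\paragraph{Filtering based methods}
For isotropic Gaussian predictors, spectral filtering is efficient and accurate with a sample size nearly linear in $p$ \citep{dks19,dkpp23}. These guarantees assume an outlier fraction below a small constant. Recent work studies unknown covariances \citep{abcs26} and contamination confined to the response \citep{dgkpx26}. Filtering extends to a majority of outliers if the data arrive in batches, each entirely good or entirely bad \citep{djks23}. We assume no batch structure.

\paragraph{Sum-of-squares based methods}
\citet{kkk19} and \citet{ry20} gave the first polynomial-time list decoders for fixed $\alpha$. The approach was extended to subspaces and covariances by \citet{bk21} and \citet{ik22}, who also improved the dependence on the accuracy. It applies beyond Gaussian predictors, but it has two limitations for our purpose. 1) It must certify that no hyperplane through the origin carries a fraction of order $\alpha$ of the inliers. A Gauss--Hermite rule with an odd number $\ell$ of nodes puts mass of order $\ell^{-1/2}$ at zero, so a certificate based on moments needs degree at least of order $\alpha^{-2}$. 2) The exponents come with unspecified constants, and so they do not give a linear sample size when $\alpha$ is slightly above $1/2$.

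\paragraph{Computational lower bounds}
\citet{dks17} obtained SQ lower bounds by hiding a univariate law with Gaussian low-order moments in an unknown direction. \citet{dks19} and \citet{dkpps21} applied this device conditionally on the response. The latter paper matches order $\alpha^{-1/2}$ moments and is the closest predecessor of our lower bound. We keep its framework and construct a law that matches $2\lfloor1/\alpha\rfloor-1$ moments.

\section{Mathematical Formulation}
\label{sec:form}

\subsection{Motivation and model description}
\label{sec:model}

Let $P$ be the law of $(\bx,y)$ in the model
\begin{equation}
\label{eq:model}
y=\bx^T\bbeta+e,\qquad \bx\sim\mathcal N(\boldsymbol 0,\bI_p),\qquad e\sim\mathcal N(0,\sigma_*^2)\ \text{independent of }\bx .
\end{equation}
First, $m\ge\alpha n$ \emph{inliers} are drawn independently from $P$. An adversary inspects them, adds $n-m$ arbitrary pairs, and reorders the sample. We know $\alpha$ and a number $\sigma>0$ with $\sigma\ge\sigma_*$. In the noiseless case $\sigma$ serves as the target accuracy. Throughout, $G$ is a standard normal variable with density $\varphi$, and $h_0,h_1,\dots$ are the Hermite polynomials, normalized by $\EE h_j(G)^2=1$.

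Take a trial vector $\bb\ne\bbeta$, and write $\rho=\|\bbeta-\bb\|_2$ and $\bu=(\bbeta-\bb)/\rho$. The residual of an inlier is $\rho\,\bu^T\bx+e$. Collect the observations whose residuals are close to $\rho t$ into a \emph{slice} $I$. Their predictor matrix satisfies
\begin{equation}
\label{eq:shift}
\bX_I\bu=t\boldsymbol 1+\boldsymbol s+\boldsymbol\varepsilon ,
\end{equation}
where $\boldsymbol s$ vanishes on the inliers and $\boldsymbol\varepsilon$ accounts for the noise and the width of the slice. This is the projected mean-shift model of \citet{slw16}, with one-dimensional complement $\bu$ and intercept $t$. All slices share the same $\bu$, and a direction correlated with $\bu$ lets us improve $\bb$.

An informal calculation explains the threshold. Ignore $\boldsymbol\varepsilon$, and suppose the adversary wants $\bX_I\bu$ to have the first $2k$ moments of $G$ in every slice. By the classical Christoffel bound \citep{a65}, a law with these moments can put mass at most $1/\sum_{j=0}^kh_j(t)^2$ at the point $t$. The inliers contribute mass $\alpha\varphi(t)\,dt$ to the slice at $t$. The total mass required is therefore at least
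\begin{equation}
\label{eq:budget}
\alpha\int\sum_{j=0}^kh_j(t)^2\,\varphi(t)\,dt=\alpha(k+1).
\end{equation}
The disguise is impossible once $\alpha(k+1)>1$. By comparison, the bound at the single location $t=0$ would require $k$ of order $\alpha^{-2}$.

From now on $k\ge1$ is an integer with $\alpha(k+1)>1$, the smallest choice being $\lfloor1/\alpha\rfloor$. We set
\[
\gamma=1-\frac1{\alpha(k+1)}\in(0,1),\qquad \delta=\frac{\gamma}{16}.
\]

\subsection{SOC regression as generalized M-estimation}

A moment discrepancy along $\bu$ is not useful by itself, because the outliers can create larger ones in many other directions. As in ROC-PCA, we let an M-estimator absorb the outliers. We do not optimize over $\bu$, however, and this keeps the problem concave.

Let $\bPhi(\bx)\in\R^D$, $D=\binom{p+k}{k}$, list the products $\prod_ih_{j_i}(x_i)$ of total degree at most $k$. They form an orthonormal basis of the polynomials of degree at most $k$ under $\mathcal N(\boldsymbol 0,\bI)$. For $\bM\succeq\boldsymbol 0$ with $\tr\bM=1$, define the \emph{outlyingness}
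\[
g_{\bM}(\bx)=\bPhi(\bx)^T\bM\bPhi(\bx).
\]
It is nonnegative and has Gaussian mean one. In each slice we consider
\begin{equation}
\label{eq:mest}
\max_{\bM}\ F(\bM)=\frac1{|I|}\sum_{i\in I}\log\{\delta+g_{\bM}(\bx_i)\}\quad\text{s.t.}\quad \bM\succeq\boldsymbol 0,\ \tr\bM=1 .
\end{equation}
The resulting weights $1/(\delta+g_{\bM})$ resemble those of \citet{t87}. Related normalizations were used for subspace recovery by \citet{hm13}, and polynomial outlyingness scores appear in \citet{lp19}. We need only an approximate solution, which the Frank--Wolfe iteration \citep{h08} provides.

\begin{theorem}
\label{th:mest}
Suppose $I\neq\emptyset$ and $\|\bPhi(\bx_i)\|_2^2\le W$ for all $i\in I$, where $W\ge1$. Start from $\bM=\bI/D$. While the largest eigenvalue of $\nabla F(\bM)$ exceeds $1+\delta$, replace $\bM$ by $(1-\epsilon)\bM+\epsilon\ba\ba^T$, where $\ba$ is a leading unit eigenvector and $\epsilon=\delta^3/W^2$. Then the iteration stops after at most $2W^2\delta^{-4}\log(1+W/\delta)$ updates, and its output satisfies
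\begin{equation}
\label{eq:cert}
\sum_{i\in I}\frac{f(\bx_i)^2}{\delta+g_{\bM}(\bx_i)}\le(1+\delta)|I|
\end{equation}
for every polynomial $f$ of degree at most $k$ with $\EE f(\bx)^2=1$ under $\mathcal N(\boldsymbol 0,\bI)$.
\end{theorem}

The theorem makes no distributional assumption. Since the summands in \eqref{eq:cert} are nonnegative, the outliers can simply be dropped from its left side. We will see that, because of \eqref{eq:budget}, the remaining inequality forces $g_{\bM}$ to depend appreciably on $\bu^T\bx$ in at least one slice. On the other hand, a nonnegative polynomial of bounded degree and mean one can depend appreciably on only a bounded number of orthogonal directions.

\section{Computation}
\label{sec:comp}

The algorithm alternates between improving the candidates and shortening the list. All its constants depend only on $(\alpha,k)$. Choose $T$ large, and then an integer $N$ large, so that $\Delta=T/N$ satisfies
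\begin{equation}
\label{eq:grid}
\EE\big[h_j(G)^21_{|G|>T/\sqrt2}\big]+4\Delta^2\max_{|t|\le2T}h_j'(t)^2\le\gamma/8,\qquad 0\le j\le k .
\end{equation}
Then put
\begin{gather*}
\pi_0=\frac{\Delta\varphi(2T)}{\sqrt2},\qquad \theta=\delta^2\pi_0,\qquad B=4Nk9^k,\qquad \kappa=\sqrt{\frac{\theta}{2B}},\qquad q=\sqrt{1-\frac{\kappa^2}4},\\
\eta=\min\Big\{\frac{\delta}{2N},\frac{\gamma}{8k}\Big\},\qquad \Lambda=\frac{18\cdot9^k}{(\delta\eta)^2},\qquad L=2\sqrt{\log(16/\gamma)},\qquad K=\frac{16Lk}{\gamma}.
\end{gather*}

\subsection{Direction update}

Given a vector $\bb$ and a radius $R$, the routine $\textsc{Refine}(\bb,R)$ has three steps.
\begin{enumerate}
\item For $-N\le l<N$, form the slice
\[
I_l=\{i:\ l\Delta R<y_i-\bx_i^T\bb\le(l+1)\Delta R,\ \|\bPhi(\bx_i)\|_2^2\le\Lambda D\}.
\]
\item Apply Theorem~\ref{th:mest} to $I_l$ with $W=\Lambda D$, and call the fitted outlyingness $g_l$. Set $g_l\equiv1$ if $I_l$ is empty.
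\item Compute $\bGamma=\sum_l\EE[\nabla g_l(\bx)\nabla g_l(\bx)^T]$ for $\bx\sim\mathcal N(\boldsymbol 0,\bI)$. Return $\bb$ together with $\bb\pm(\kappa R/2)\bv$, for each member $\bv$ of an orthonormal eigenbasis of $\bGamma$ whose eigenvalue is at least $\theta/2$.
\end{enumerate}
The matrix $\bGamma$ is obtained exactly from Gaussian moments. Slicing goes back to \citet{l91}, and \citet{dkpp23} condition on the response in robust regression. Gradient outer products are due to \citet{s93}. \citet{dikz25} also use conditional moments to find relevant directions iteratively, in a setting with clean predictors.

\subsection{List reduction}

Repeated refinement multiplies the number of candidates. To reduce it we need anti-concentration only along the differences of current candidates. This can be checked by linear programming, much as \citet{dks18} did for mean estimation.

Given a list $\cL$ and a radius $R$, let $A(\bb)=\{i:|y_i-\bx_i^T\bb|\le LR\}$. Call $\bb\in\cL$ \emph{admissible} if there is $\boldsymbol w\in[0,1]^n$, supported on $A(\bb)$, such that
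\begin{equation}
\label{eq:lp}
\sum_iw_i\ge\Big(1-\frac\gamma4\Big)\alpha n,\qquad
\sum_{i\in A(\bb')}w_i\le\frac{\gamma\alpha n}{4k}\quad\text{for all }\bb'\in\cL\text{ with }\|\bb'-\bb\|_2>KR .
\end{equation}
The routine $\textsc{Reduce}(\cL,R)$ greedily selects a maximal set of admissible vectors with pairwise distances greater than $KR$.

\paragraph{Progressive refinement}
Let $J$ be the least integer with $q^J\le1/(2K+2)$. SOC regression starts from $\cL=\{\boldsymbol 0\}$ and $R=2\max_i|y_i|$, and proceeds as follows.
\begin{quote}
\textbf{while} $R\ge4(K+1)\sigma\sqrt{k/\gamma}$\\
\hspace*{1.5em}\textbf{for} $j=0,\dots,J-1$:\quad $\cL\leftarrow\bigcup_{\bb\in\cL}\textsc{Refine}(\bb,q^jR)$\\
\hspace*{1.5em}$\cL\leftarrow\textsc{Reduce}(\cL,R/(2K+2))$\\
\hspace*{1.5em}$R\leftarrow R/2$\\
\textbf{return} $\cL$
\end{quote}
The same sample is used in every round. In stating running times we count arithmetic operations and treat symmetric eigendecomposition as a polynomial-time primitive.

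\section{Non-asymptotic Analysis of SOC Regression}
\label{sec:theory}

\begin{theorem}
\label{th:upper}
Let $\alpha\in(0,1]$, and let $k\ge1$ be an integer with $\alpha(k+1)>1$. There are $C,c>0$, depending only on $(\alpha,k)$, such that the following holds in the model of Section~\ref{sec:model} whenever $n\ge Cp^k$. With probability at least $1-\exp(-cn)$, for every choice of the outliers, SOC regression returns a list $\cL$ with $|\cL|\le k$ and
\begin{equation}
\label{eq:err}
\min_{\bb\in\cL}\|\bb-\bbeta\|_2\le132\,\sigma\,(k/\gamma)^{3/2}\sqrt{\log(16/\gamma)} .
\end{equation}
Its running time is at most $Cn^{O(1)}\log(2+\max_i|y_i|/\sigma)$, with an absolute exponent.
\end{theorem}

Taking $k=\lfloor1/\alpha\rfloor$ gives sample size $O(p^{\lfloor1/\alpha\rfloor})$ with no logarithmic factor. The list cannot be shorter, since the data may consist of $\lfloor1/\alpha\rfloor$ equally large groups following distant regression models. When $\alpha>1/2$ we have $k=1$. We then obtain a single estimate with error $O(\sigma)$ from $O(p)$ observations, at any outlier fraction below one half. For noiseless inliers, the running time is logarithmic in the inverse accuracy.

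The factor in \eqref{eq:err} grows as $\alpha$ decreases to $1/(k+1)$. The choice $k=\lceil2/\alpha\rceil$ avoids this and gives error $O(\sigma\alpha^{-3/2})$ from $O(p^{\lceil2/\alpha\rceil})$ observations. We make no claim that this power of $\alpha$ in the error is optimal. The theorem also covers independent draws from a mixture $\alpha P+(1-\alpha)O$ with $O$ arbitrary. For that, condition on the number of inliers and replace $\alpha$ by a slightly smaller number that still exceeds $1/(k+1)$.

We next show that the exponent is sharp in two standard models of computation. An SQ algorithm accesses a distribution through the oracle $\mathrm{VSTAT}(n)$ of \citet{f17}, which plays the role of $n$ observations. Given a $[0,1]$-valued function with mean $a$, the oracle may return any number within $\max\{1/n,\sqrt{a(1-a)/n}\}$ of $a$. A statistic has \emph{sample degree} at most $\ell$ if it is a sum of square-integrable functions of at most $\ell$ observations each \citep[cf.][]{b21}. This includes the square-integrable polynomials of degree at most $\ell$.

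\begin{theorem}
\label{th:lower}
Let $\alpha\in(0,1)$, $k=\lfloor1/\alpha\rfloor$, $\sigma\in(0,1/2]$ and $p\ge2$. For each unit vector $\bv\in\R^p$ there is a mixture $P_{\bv}=\alpha P+(1-\alpha)O_{\bv}$, where $P$ is given by \eqref{eq:model} with $\bbeta=\sqrt{1-\sigma^2}\,\bv$ and $\sigma_*=\sigma$, such that the following holds with $C,c>0$ depending only on $(\alpha,\sigma)$.

(i) Suppose a randomized algorithm makes at most $Q$ queries to $\mathrm{VSTAT}(n)$, $n\ge1$, and returns at most $Q$ vectors. Suppose that, for every $P_{\bv}$ and every valid oracle, one of them is within $1/2$ of $\bbeta$ with probability at least $2/3$. Then
\[
n\ge c\,\{p/\log(Qp)\}^{k}.
\]

(ii) There is a law $P_0$, under which $\bx$ and $y$ are independent, with the following property. If $\bv$ is uniform on the sphere and $n\le cp^k/\ell^{k-1}$, then every statistic $f$ of sample degree at most $\ell$ satisfies
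\[
\big(\EE_{\bv}\EE_{P_{\bv}^n}f-\EE_{P_0^n}f\big)^2\le C\,\frac{n\ell^{k-1}}{p^k}\,\Var_{P_0^n}f .
\]
\end{theorem}

Fix $\sigma$ small enough that the right side of \eqref{eq:err} is below $1/2$. Then SOC regression solves the problem in part (i) with $O(p^{\lfloor1/\alpha\rfloor})$ observations. An SQ algorithm with polynomially many queries needs the same number up to a power of $\log p$, even if it may return a polynomially long list. This holds for every $\alpha\in(0,1)$, including the endpoints $1/2,1/3,\dots$ of the steps.

\section{Conclusion}
\label{sec:concl}

Slicing by residuals turns list-decodable regression into a family of projected mean-shift models with a common complement. Summing the Christoffel bound over their intercepts identifies $\lfloor1/\alpha\rfloor$ as the exponent of the computational sample complexity. A concave M-estimation problem attains it.

Our results concern fixed $\alpha$. The constants are very large, so the algorithm is a theoretical one as it stands. We also rely on Gaussian predictors with known covariance, and on an adversary who adds points but does not delete inliers. The lower bounds apply to the two stated models of computation, not to all algorithms. Reducing the constants and finding the exponent for an unknown covariance are natural next problems.

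\section{Proofs}
\label{sec:proofs}

We use the following standard facts about Gaussian polynomials \citep[Chapters 9 and 11]{o14}. If $f$ has degree at most $j$, then
\begin{equation}
\label{eq:facts}
\EE f^4\le9^j(\EE f^2)^2,\qquad \Var f\le\EE\|\nabla f\|_2^2\le j\,\EE f^2 .
\end{equation}
If $(z,t)$ are jointly Gaussian and standardized with correlation $\varrho$, then $\EE[h_j(z)\mid t]=\varrho^jh_j(t)$.

\subsection{Proof of Theorem~\ref{th:mest}}

Write $\bPhi_i=\bPhi(\bx_i)$. We have
\[
\nabla F(\bM)=\frac1{|I|}\sum_{i\in I}\frac{\bPhi_i\bPhi_i^T}{\delta+g_{\bM}(\bx_i)},\qquad\text{so}\qquad\langle\nabla F(\bM),\bM\rangle\le1 .
\]
Whenever an update is made, the derivative of $F$ at $\bM$ in the direction $\ba\ba^T-\bM$ therefore exceeds $\delta$. Both $(\ba^T\bPhi_i)^2$ and $g_{\bM}(\bx_i)$ lie in $[0,W]$, so the second derivative along this segment is at least $-W^2/\delta^2$. Each update thus increases $F$ by at least
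\[
\epsilon\delta-\frac{\epsilon^2W^2}{2\delta^2}=\frac{\delta^4}{2W^2}.
\]
Since $\log\delta\le F\le\log(\delta+W)$, the bound on the number of updates follows. At termination $\nabla F(\bM)\preceq(1+\delta)\bI$. Every $f$ in the statement equals $\ba^T\bPhi$ for a unit vector $\ba$, which gives \eqref{eq:cert}. \qed

\subsection{Proof of Theorem~\ref{th:upper}}

Let $P_m$ be the empirical law of the inliers, and write $P[\cdot]$ and $P_m[\cdot]$ for expectations. A \emph{slab} is the preimage of an interval under a linear function of $(\bx,y)$. The first lemma is the only probabilistic step. Its uniformity is what permits adaptive outliers and the reuse of the sample.

\begin{lemma}
\label{lem:unif}
There are $C,c>0$, depending only on $(\alpha,k)$, such that for $m\ge CD$ the following holds with probability at least $1-\exp(-cm)$. For all slabs $S$, all $\bM\succeq\boldsymbol 0$, and all polynomials $f(\bx)$ of degree at most $k$ with $P[f^2]=1$,
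\begin{gather}
|P_m(S)-P(S)|\le\eta,\label{eq:slab}\\
P_m\Big[\frac{1_S\,1_{\|\bPhi\|_2^2\le\Lambda D}\,f^2}{\delta+g_{\bM}}\Big]\ge P\Big[\frac{1_S\,f^2}{\delta+g_{\bM}}\Big]-\eta .\label{eq:unif}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal A$ consist of the single set $\{\|\bPhi\|_2^2>\Lambda D\}$ and of all sets
\[
S\cap\{|f_0|>a_0\}\cap\{|f_1|\le a_1\}\cap\{|f_2|\le a_2\},
\]
where $S$ is a slab and $f_0,f_1,f_2$ are polynomials in $\bx$ of degree at most $k$. In particular, $\mathcal A$ contains all slabs. Each displayed set is a Boolean combination of eight halfspaces in the coordinates $(\bPhi(\bx),y)\in\R^{D+1}$. By Sauer's lemma, $\mathcal A$ has at most $\exp\{O(D\log(m/D))\}$ traces on $m\ge CD$ points. The Vapnik--Chervonenkis inequality \citep[Theorem 12.5]{dgl96} bounds the probability that $\sup_{\mathcal A}|P_m-P|>\epsilon$ by eight times this number times $\exp(-m\epsilon^2/32)$. Hence, for $C$ large,
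\[
\sup_{A\in\mathcal A}|P_m(A)-P(A)|\le1/\Lambda
\]
with the stated probability. As $1/\Lambda\le\eta$, this proves \eqref{eq:slab}.

For \eqref{eq:unif}, we write the weight as a mixture of indicators. Let $\boldsymbol\xi_1,\boldsymbol\xi_2\sim\mathcal N(\boldsymbol 0,\bM/\delta)$, and let $a_1,a_2$ satisfy $\Pr(a_j\ge s)=\exp(-s^2/2)$ for $s\ge0$. Take all four independent. For fixed $\bx$,
\[
\Pr\big(|\boldsymbol\xi_j^T\bPhi(\bx)|\le a_j,\ j=1,2\big)=\Big(\EE\exp\{-(\boldsymbol\xi_1^T\bPhi(\bx))^2/2\}\Big)^2=\frac{\delta}{\delta+g_{\bM}(\bx)} .
\]
Put $H=3\cdot9^k/(\delta\eta)$. Since $\min(f^2,H)=\int_0^H1_{|f|>\sqrt s}\,ds$, the function
\[
\psi=\frac{1_S\min(f^2,H)}{\delta+g_{\bM}}
\]
is $H/\delta$ times a mixture of indicators of sets in $\mathcal A$. Therefore $P_m[\psi]\ge P[\psi]-H/(\delta\Lambda)$.

Because $P[\|\bPhi\|_2^2]=D$, Markov's inequality gives $P_m(\|\bPhi\|_2^2>\Lambda D)\le2/\Lambda$. Removing these points lowers $P_m[\psi]$ by at most $2H/(\delta\Lambda)$. By \eqref{eq:facts}, truncation at $H$ lowers the expectation under $P$ by at most $P[f^4]/(H\delta)\le\eta/3$. The total loss is at most $3H/(\delta\Lambda)+\eta/3=5\eta/6$.
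\end{proof}

From here on we work on the event of Lemma~\ref{lem:unif}. Expectations are taken over a fresh pair $(\bx,y)\sim P$, with all data-dependent quantities held fixed.

\begin{lemma}
\label{lem:refine}
$\textsc{Refine}(\bb,R)$ returns at most $1+4B/\theta$ vectors. If $\|\bb-\bbeta\|_2\le R$ and $R\ge2\sigma\sqrt{k/\gamma}$, then one of them is within $qR$ of $\bbeta$.
\end{lemma}

\begin{proof}
Each $g_l$ is a convex combination of squares of polynomials with degree at most $k$ and unit norm. So $\EE g_l=1$, and \eqref{eq:facts} gives $\EE g_l^2\le9^k$ and $\EE\|\nabla g_l\|_2^2\le2k9^k$. Thus $\tr\bGamma\le B$, and at most $2B/\theta$ eigenvalues reach $\theta/2$. This proves the first claim.

Let $\rho=\|\bbeta-\bb\|_2$. If $\rho<R/2$, then $\bb$ itself is within $qR$ of $\bbeta$. Assume therefore that $R/2\le\rho\le R$, so that $\rho^2\ge k\sigma^2/\gamma\ge\sigma^2$. Define
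\[
\bu=\frac{\bbeta-\bb}{\rho},\qquad z=\bu^T\bx,\qquad \tau=\sqrt{\rho^2+\sigma_*^2},\qquad t=\frac{y-\bx^T\bb}{\tau}.
\]
Then $z$ and $t$ are standard normal with correlation $\varrho=\rho/\tau$. Moreover $\varrho^2\ge1-\gamma/k$ and $1/\sqrt2\le R/\tau\le2$.

\emph{Step 1: the mass needed to hide the inliers.}
Let $S_l$ be the slab $\{l\Delta R<y-\bx^T\bb\le(l+1)\Delta R\}$, and let $\pi_l=P(S_l)$. In terms of $t$, these slabs are intervals with length in $[\Delta/\sqrt2,2\Delta]$. They lie in $[-2T,2T]$ and cover $(-T/\sqrt2,T/\sqrt2)$. In particular $\pi_l\ge\pi_0$. For $j\le k$, \eqref{eq:grid} gives
\[
\sum_l\pi_l\,\EE[h_j(t)\mid S_l]^2=\EE\big[h_j(t)^21_{\cup_lS_l}\big]-\sum_l\pi_l\Var(h_j(t)\mid S_l)\ge1-\gamma/8 .
\]
Put $a_{lj}=\EE[h_j(z)\mid S_l]=\varrho^j\EE[h_j(t)\mid S_l]$ and $A_l=\sum_{j=0}^ka_{lj}^2\ge1$. Since $\varrho^{2j}\ge1-j\gamma/k$,
\begin{equation}
\label{eq:mass}
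\alpha\sum_l\pi_lA_l\ge\alpha(k+1)\Big(1-\frac\gamma8\Big)\Big(1-\frac\gamma2\Big)\ge\frac{1-5\gamma/8}{1-\gamma}\ge1+6\delta .
\end{equation}

\emph{Step 2: in some slice the inliers have large outlyingness.}
The polynomial $f_l(\bx)=A_l^{-1/2}\sum_{j=0}^ka_{lj}h_j(z)$ satisfies $\EE f_l^2=1$ and $\EE[f_l\mid S_l]=A_l^{1/2}$. Apply \eqref{eq:cert} to $f_l$, which is trivial for an empty slice, and keep only the inliers on its left side. By $m\ge\alpha n$, \eqref{eq:unif} and the Cauchy--Schwarz inequality,
\begin{align*}
(1+\delta)\frac{|I_l|}n&\ge\alpha P\Big[\frac{1_{S_l}f_l^2}{\delta+g_l}\Big]-\eta
\ge\alpha\frac{P[1_{S_l}f_l]^2}{P[1_{S_l}(\delta+g_l)]}-\eta
=\frac{\alpha\pi_lA_l}{\delta+\EE[g_l\mid S_l]}-\eta .
\end{align*}
Suppose that $\EE[g_l\mid S_l]\le1+\delta$ for every $l$. The slices are disjoint and $2N\eta\le\delta$. Summing over $l$ and using \eqref{eq:mass} gives $(1+2\delta)^2\ge1+6\delta$, which is false for $0<\delta<1/2$. Hence $\EE[g_l\mid S_l]>1+\delta$ for some $l$.

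\emph{Step 3: extracting a direction.}
For this $l$, let $\bar g(z)=\EE[g_l\mid z]$. The vector $\bx-z\bu$ is independent of $(z,t)$, so
\[
\delta\pi_l<\operatorname{Cov}(g_l,1_{S_l})=\operatorname{Cov}(\bar g(z),1_{S_l})\le\sqrt{\pi_l\Var\bar g(z)} .
\]
Also $\bar g'(z)=\EE[\bu^T\nabla g_l\mid z]$. Jensen's inequality and \eqref{eq:facts} then yield
\[
\bu^T\bGamma\bu\ge\EE(\bu^T\nabla g_l)^2\ge\EE\bar g'(z)^2\ge\Var\bar g(z)\ge\delta^2\pi_0=\theta .
\]
The eigenvalues below $\theta/2$ contribute at most $\theta/2$ to $\bu^T\bGamma\bu$, and the others sum to at most $B$. So one of the selected eigenvectors satisfies $(\bu^T\bv)^2\ge\theta/(2B)=\kappa^2$. Choosing its sign so that $\bu^T\bv\ge\kappa$, we obtain
\[
\|\bbeta-\bb-(\kappa R/2)\bv\|_2^2\le\rho^2-\kappa^2R\rho+\kappa^2R^2/4\le(1-\kappa^2/4)R^2=q^2R^2 .\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:reduce}
$\textsc{Reduce}(\cL,R)$ returns at most $k$ vectors. If $R\ge\sigma$ and some $\bb^o\in\cL$ is within $R$ of $\bbeta$, then one of them is within $(K+1)R$ of $\bbeta$.
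\end{lemma}

\begin{proof}
Suppose that $\bb_0,\dots,\bb_k$ are admissible with weights $\boldsymbol w^{(0)},\dots,\boldsymbol w^{(k)}$, and that their pairwise distances exceed $KR$. For every $i$,
\[
\sum_jw_i^{(j)}\le1+\sum_j\sum_{j'\ne j}w_i^{(j)}1_{i\in A(\bb_{j'})} .
\]
Indeed, the left side is at most one if $i$ lies in at most one of the sets $A(\bb_j)$. Otherwise the double sum dominates it. Summing over $i$ and using \eqref{eq:lp} gives $(k+1)\alpha(1-\gamma/2)\le1$. This contradicts $(k+1)\alpha=1/(1-\gamma)$.

For the second claim, it suffices by maximality to show that $\bb^o$ is admissible. Let $w_i=\alpha n/m$ for the inliers in $A(\bb^o)$, and $w_i=0$ otherwise. Under $P$, the residual from $\bb^o$ is centered normal with variance at most $2R^2$. It exceeds $LR$ in absolute value with probability at most $2\exp(-L^2/4)=\gamma/8$. So \eqref{eq:slab} gives the first condition in \eqref{eq:lp}.

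Now let $\|\bb'-\bb^o\|_2>KR$. Any $i\in A(\bb^o)\cap A(\bb')$ satisfies $|\bx_i^T(\bb'-\bb^o)|\le2LR$. This slab has probability at most $2L/K=\gamma/(8k)$ under $P$, and thus at most $\gamma/(4k)$ under $P_m$. This gives the second condition.
\end{proof}

We can now finish the proof. Since $D\le(2p)^k$ and $m\ge\alpha n$, Lemma~\ref{lem:unif} applies when $n\ge Cp^k$. We claim that whenever the \textbf{while} condition is tested, $|\cL|\le k$ and some member of $\cL$ is within $R$ of $\bbeta$.

If $\bbeta\ne\boldsymbol 0$, then $P(|y|\le\|\bbeta\|_2/2)<0.4$. By \eqref{eq:slab}, some inlier has $|y_i|>\|\bbeta\|_2/2$. So the claim holds initially. Within a pass of the loop, each radius $q^jR$ with $j<J$ exceeds $R/(2K+2)\ge2\sigma\sqrt{k/\gamma}$. After $J$ applications of Lemma~\ref{lem:refine}, the list has a member within $q^JR\le R/(2K+2)$ of $\bbeta$. Lemma~\ref{lem:reduce} then leaves at most $k$ vectors, one of them within $R/2$. This proves the claim.

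At termination $R<4(K+1)\sigma\sqrt{k/\gamma}$. Since $K+1\le33(k/\gamma)\sqrt{\log(16/\gamma)}$, we get \eqref{eq:err}.

There are $O(\log(2+\max_i|y_i|/\sigma))$ passes. The list never has more than $k(1+4B/\theta)^J$ members, a number depending only on $(\alpha,k)$. Each pass therefore involves a bounded number of runs of Theorem~\ref{th:mest}, Gaussian moment calculations for polynomials with at most $D^2$ terms, eigendecompositions, and linear programs in $n$ variables. Since $D\le n$, the running time follows. \qed

\subsection{Proof of Theorem~\ref{th:lower}}

Put $\varrho=(1-\sigma^2)^{1/4}$ and $\varsigma=\sqrt{1-\varrho^2}>0$.

\begin{lemma}
\label{lem:match}
There is a random pair $(t,y)$, with law depending only on $(\alpha,\sigma)$, such that:
\begin{enumerate}
\item[(a)] its law is a mixture, with weight $\alpha$ on the standardized bivariate normal law with correlation $\varrho$, and weight $1-\alpha$ on a law under which $t$ is bounded;
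\item[(b)] $\EE[h_j(t)\mid y]=0$ for $1\le j\le2k-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in\R$ let $t_y=\varrho y+\varsigma G$. Let $\lambda(y)$ be the largest eigenvalue of the $k\times k$ matrix with entries $\EE[h_i(t_y)h_j(t_y)]$, $0\le i,j<k$. This matrix is positive definite, and its trace is a polynomial in $y$ whose integral against $\varphi$ equals $k$. If $k\ge2$, it follows that $\int\lambda\varphi<k\le1/\alpha$. If $k=1$, then $\int\lambda\varphi=1<1/\alpha$. In both cases we can choose $\zeta>0$ such that
\[
\omega(y)=\lambda(y)\{1+\zeta(1+|y|)\}\qquad\text{satisfies}\qquad\alpha\int\omega\varphi=1 .
\]

Define a linear functional on univariate polynomials by
\[
\mathcal F_y(f)=\omega(y)\,\EE f(G)-\EE f(t_y).
\]
For $\deg f<k$, the definition of $\lambda$ gives
\begin{equation}
\label{eq:pos}
\mathcal F_y(f^2)\ge\zeta(1+|y|)\lambda(y)\,\EE f(G)^2 .
\end{equation}
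By finite dimensionality, there is $C_k$ such that $|\EE[Gf(G)^2]|\le C_k\EE f(G)^2$ for all such $f$. Apply this to $f$ and to $f(\varrho y+\varsigma\,\cdot)$. Writing $s$ for the argument of the polynomials, we get
\begin{equation}
\label{eq:node}
|\mathcal F_y(sf^2)|\le\{C_k\omega(y)+(|y|+C_k)\lambda(y)\}\,\EE f(G)^2\le B'\mathcal F_y(f^2),
\end{equation}
where $B'=C_k+(2C_k+1)/\zeta$ does not depend on $y$.

We now carry out the usual Gauss quadrature construction. By \eqref{eq:pos}, $\langle f,\tilde f\rangle=\mathcal F_y(f\tilde f)$ is an inner product on the polynomials of degree below $k$. Define a self-adjoint operator $\mathcal J$ on this space by $\langle\mathcal Jf,\tilde f\rangle=\mathcal F_y(sf\tilde f)$. Then $\mathcal J^i1=s^i$ for $i<k$, and $\|\mathcal J\|\le B'$ by \eqref{eq:node}. Let $\nu_y$ be the spectral measure of $\mathcal J$ at the vector $1$. It is supported on $[-B',B']$ and is weakly continuous in $y$. Every $j\le2k-1$ can be written as $i+i'$ or $i+i'+1$ with $0\le i,i'<k$. Hence
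\[
\int s^j\,d\nu_y=\langle\mathcal J^j1,1\rangle=\mathcal F_y(s^j),\qquad 0\le j\le2k-1 .
\]

Let $(t,y)$ have the law $\alpha\varphi(y)\,dy\,\{\operatorname{Law}(t_y)+\nu_y\}(dt)$. The measure in braces has mass $\omega(y)$, so this is a probability law, and it satisfies (a). For $\deg f\le2k-1$,
\[
\EE[f(t)\mid y]=\frac{\EE f(t_y)+\mathcal F_y(f)}{\omega(y)}=\EE f(G),
\]
which is (b).
\end{proof}

Draw $(t,y)$ from Lemma~\ref{lem:match}. Set $z=\varrho t+\varsigma G'$ and $\bx=z\bv+\bx^\perp$, where $G'\sim\mathcal N(0,1)$ and $\bx^\perp\sim\mathcal N(\boldsymbol 0,\bI-\bv\bv^T)$ are independent of each other and of $(t,y)$. Let $P_{\bv}$ be the law of $(\bx,y)$. In the component of weight $\alpha$, the pair $(z,y)$ is standardized normal with correlation $\varrho^2=\sqrt{1-\sigma^2}$. That component is therefore the required law $P$.

Let $P_0$ be the product of $\mathcal N(\boldsymbol 0,\bI)$ and the law of $y$, and let $Z_{\bv}=dP_{\bv}/dP_0$. The squared $L^2(\varphi)$ norm of the likelihood ratio of $\mathcal N(\varrho t,\varsigma^2)$ to $\mathcal N(0,1)$ is $(1-\varrho^4)^{-1/2}\exp\{\varrho^2t^2/(1+\varrho^2)\}$. By Jensen's inequality,
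\[
\chi:=\EE_{P_0}Z_{\bv}^2\le(1-\varrho^4)^{-1/2}\,\EE\exp\{\varrho^2t^2/(1+\varrho^2)\}<\infty ,
\]
where finiteness follows from (a) and $\varrho^2/(1+\varrho^2)<1/2$. The number $\chi\ge1$ depends only on $(\alpha,\sigma)$.

In $L^2(P_0)$ we have $Z_{\bv}=\sum_ja_j(y)h_j(\bv^T\bx)$ with $a_j(y)=\varrho^j\EE[h_j(t)\mid y]$. By (b), the terms $1\le j\le2k-1$ vanish. Consequently,
\begin{equation}
\label{eq:corr}
\big|\EE_{P_0}(Z_{\bv}-1)(Z_{\bv'}-1)\big|=\Big|\sum_{j\ge2k}(\bv^T\bv')^j\,\EE a_j(y)^2\Big|\le\chi\,|\bv^T\bv'|^{2k}.
\end{equation}
The rest follows the arguments of \citet{f17} and \citet{b21}. We include the details.

\emph{Part (i).}
Let $V=4Qp^k$ and $\epsilon^2=5(\log V)/p$. If $\epsilon>1/4$, then $p/\log(Qp)$ is bounded in terms of $k$, and the claim holds for small $c$. Assume $\epsilon\le1/4$. Hoeffding's inequality for random sign vectors gives a set $\mathcal V$ of $V$ unit vectors with pairwise inner products at most $\epsilon$ in absolute value. The corresponding coefficient vectors $\bbeta$ are at squared distance at least $2(1-\sigma^2)(1-\epsilon)>1$ from one another.

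Suppose that $4n\chi\epsilon^{2k}\le1$. Fix a query $f$, and write $a_0$ and $a_{\bv}$ for its means under $P_0$ and $P_{\bv}$. Call $\bv\in\mathcal V$ \emph{exposed} if $a_0$ is not a valid answer for $P_{\bv}$. For such a $\bv$, the difference $d_{\bv}=|a_{\bv}-a_0|$ satisfies $d_{\bv}>1/n$ and $nd_{\bv}^2>a_{\bv}(1-a_{\bv})$. Hence
\[
0<\Var_{P_0}f\le a_0(1-a_0)\le a_{\bv}(1-a_{\bv})+d_{\bv}<2nd_{\bv}^2 .
\]
Suppose $E\ge1$ vectors are exposed. Summing over them, and applying the Cauchy--Schwarz inequality with \eqref{eq:corr}, gives
\[
E\sqrt{\frac{\Var_{P_0}f}{2n}}<\sum_{\bv\text{ exposed}}\pm\EE_{P_0}[(Z_{\bv}-1)(f-a_0)]\le\sqrt{\Var_{P_0}f}\,\sqrt{E\chi+E^2\chi\epsilon^{2k}} .
\]
It follows that $E<4n\chi\le\epsilon^{-2k}\le p^k$.

Consider the oracle that answers $a_0$ whenever this is valid, and $a_{\bv}$ otherwise. Fix the random seed and run the algorithm with the answers $a_0$. Its queries expose at most $Qp^k$ members of $\mathcal V$. For every other member the actual run is identical, so the output list is the same. That list is within $1/2$ of at most $Q$ of the coefficient vectors. For $\bv$ uniform on $\mathcal V$, the success probability is thus at most $(Qp^k+Q)/V\le1/2$, a contradiction. Therefore $n>1/(4\chi\epsilon^{2k})$. Since $\log V\le(k+2)\log(Qp)$, part (i) follows.

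\emph{Part (ii).}
The likelihood ratio of $n$ observations is
\[
\sum_{I\subset\{1,\dots,n\}}\ \prod_{i\in I}\{Z_{\bv}(\bx_i,y_i)-1\}.
\]
Terms with different $I$ are orthogonal under $P_0^n$, and those with $|I|>\ell$ are orthogonal to $f$. For independent uniform $\bv,\bv'$ and a positive integer $a$, we have $\EE(\bv^T\bv')^{2a}\le(2a/p)^a$. By the Cauchy--Schwarz inequality and \eqref{eq:corr}, the left side in (ii) is at most $\Var_{P_0^n}f$ times
\[
\sum_{j=1}^{\ell}\binom nj\chi^j\Big(\frac{2kj}p\Big)^{kj}\le\sum_{j=1}^{\ell}\Big\{\frac{3\chi(2k)^k\,n\ell^{k-1}}{p^k}\Big\}^j .
\]
For small $c$ the quantity in braces is at most $1/2$, and the sum is at most twice its first term. \qed

\begin{thebibliography}{99}
\small

\bibitem[Adil et al.(2026)]{abcs26}
Adil, D., B{\l}asiok, J., Chen, H., and Sridharan, D.~N. (2026). On efficient robust regression with subquadratic samples. arXiv:2605.18042.

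\bibitem[Akhiezer(1965)]{a65}
Akhiezer, N.~I. (1965). \emph{The Classical Moment Problem}. Oliver \& Boyd.

\bibitem[Bakshi and Kothari(2021)]{bk21}
Bakshi, A. and Kothari, P.~K. (2021). List-decodable subspace recovery: dimension independent error in polynomial time. In \emph{SODA}.

\bibitem[Brennan et al.(2021)]{b21}
Brennan, M., Bresler, G., Hopkins, S.~B., Li, J., and Schramm, T. (2021). Statistical query algorithms and low-degree tests are almost equivalent. In \emph{COLT}.

\bibitem[Charikar et al.(2017)]{csv17}
Charikar, M., Steinhardt, J., and Valiant, G. (2017). Learning from untrusted data. In \emph{STOC}.

\bibitem[Das et al.(2023)]{djks23}
Das, A., Jain, A., Kong, W., and Sen, R. (2023). Efficient list-decodable regression using batches. In \emph{ICML}.

\bibitem[Devroye et al.(1996)]{dgl96}
Devroye, L., Gy\"orfi, L., and Lugosi, G. (1996). \emph{A Probabilistic Theory of Pattern Recognition}. Springer.

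\bibitem[Diakonikolas et al.(2017)]{dks17}
Diakonikolas, I., Kane, D.~M., and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. In \emph{FOCS}.

\bibitem[Diakonikolas et al.(2018)]{dks18}
Diakonikolas, I., Kane, D.~M., and Stewart, A. (2018). List-decodable robust mean estimation and learning mixtures of spherical Gaussians. In \emph{STOC}.

\bibitem[Diakonikolas et al.(2019)]{dks19}
Diakonikolas, I., Kong, W., and Stewart, A. (2019). Efficient algorithms and lower bounds for robust linear regression. In \emph{SODA}.

\bibitem[Diakonikolas et al.(2021)]{dkpps21}
Diakonikolas, I., Kane, D.~M., Pensia, A., Pittas, T., and Stewart, A. (2021). Statistical query lower bounds for list-decodable linear regression. In \emph{NeurIPS}.

\bibitem[Diakonikolas et al.(2023)]{dkpp23}
Diakonikolas, I., Kane, D.~M., Pensia, A., and Pittas, T. (2023). Near-optimal algorithms for Gaussians with Huber contamination: mean estimation and linear regression. arXiv:2312.01547.

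\bibitem[Diakonikolas et al.(2025)]{dikz25}
Diakonikolas, I., Iakovidis, G., Kane, D.~M., and Zarifis, N. (2025). Robust learning of multi-index models via iterative subspace approximation. Preprint.

\bibitem[Diakonikolas et al.(2026)]{dgkpx26}
Diakonikolas, I., Gao, C., Kane, D.~M., Pensia, A., and Xie, D. (2026). Robust regression with adaptive contamination in response: optimal rates and computational barriers. arXiv:2604.04228.

\bibitem[Dwork et al.(2007)]{dmt07}
Dwork, C., McSherry, F., and Talwar, K. (2007). The price of privacy and the limits of LP decoding. In \emph{STOC}.

\bibitem[Feldman et al.(2017)]{f17}
Feldman, V., Grigorescu, E., Reyzin, L., Vempala, S., and Xiao, Y. (2017). Statistical algorithms and a lower bound for detecting planted cliques. \emph{Journal of the ACM}, 64.

\bibitem[Hardt and Moitra(2013)]{hm13}
Hardt, M. and Moitra, A. (2013). Algorithms and hardness for robust subspace recovery. In \emph{COLT}.

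\bibitem[Hazan(2008)]{h08}
Hazan, E. (2008). Sparse approximate solutions to semidefinite programs. In \emph{LATIN}.

\bibitem[Ivkov and Kothari(2022)]{ik22}
Ivkov, M. and Kothari, P.~K. (2022). List-decodable covariance estimation. In \emph{STOC}.

\bibitem[Karmalkar et al.(2019)]{kkk19}
Karmalkar, S., Klivans, A., and Kothari, P.~K. (2019). List-decodable linear regression. In \emph{NeurIPS}.

\bibitem[Lasserre and Pauwels(2019)]{lp19}
Lasserre, J.~B. and Pauwels, E. (2019). The empirical Christoffel function with applications in data analysis. \emph{Advances in Computational Mathematics}, 45.

\bibitem[Li(1991)]{l91}
Li, K.-C. (1991). Sliced inverse regression for dimension reduction. \emph{Journal of the American Statistical Association}, 86.

\bibitem[O'Donnell(2014)]{o14}
O'Donnell, R. (2014). \emph{Analysis of Boolean Functions}. Cambridge University Press.

\bibitem[Raghavendra and Yau(2020)]{ry20}
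Raghavendra, P. and Yau, M. (2020). List decodable learning via sum of squares. In \emph{SODA}.

\bibitem[Rousseeuw(1984)]{r84}
Rousseeuw, P.~J. (1984). Least median of squares regression. \emph{Journal of the American Statistical Association}, 79.

\bibitem[Samarov(1993)]{s93}
Samarov, A.~M. (1993). Exploring regression structure using nonparametric functional estimation. \emph{Journal of the American Statistical Association}, 88.

\bibitem[She et al.(2016)]{slw16}
She, Y., Li, S., and Wu, D. (2016). Robust orthogonal complement principal component analysis. \emph{Journal of the American Statistical Association}, 111. arXiv:1410.1173.

\bibitem[She and Owen(2011)]{so11}
She, Y. and Owen, A.~B. (2011). Outlier detection using nonconvex penalized regression. \emph{Journal of the American Statistical Association}, 106.

\bibitem[Tyler(1987)]{t87}
Tyler, D.~E. (1987). A distribution-free M-estimator of multivariate scatter. \emph{Annals of Statistics}, 15.

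\end{thebibliography}

\end{document}
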